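\documentclass[10pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,enumerate,esint,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Heis}{\mathbb H}
\newcommand{\Sp}{\mathbb S}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathbf E}
\newcommand{\ot}{\mathrm{ot}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\diam}{diam}

\title[Contact branched coverings and ellipticity]{Contact branched coverings and Heisenberg quasiregular ellipticity in higher dimensions}
\author{Claude}
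\date{Autonomous unpublished manuscript}
\keywords{Quasiregular mapping, contact manifold, Heisenberg group, branched covering, $h$-principle, Legendrian surgery}

\begin{document}

\begin{abstract}
We prove that every $\pi_1$-surjective map of large degree between closed contact manifolds of dimension $2n+1\ge5$ is homotopic to a contact branched covering, and hence to a sub-Riemannian quasiregular mapping. Both contact structures are arbitrary, and the threshold for the degree depends only on $n$. As an application, a closed simply connected contact $5$-manifold admits a nonconstant quasiregular mapping from the Heisenberg group $\Heis^2$ if and only if its second Betti number is at most $5$. We classify in the same way the $(n-1)$-connected targets of $\Heis^n$, and show that in dimension $7$ the real cohomology ring does not decide the question.

The proof first produces a branched covering with an overtwisted source. The surgeries which lead back to the given contact structure are then carried out by cutting and regluing its sheets.
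\end{abstract}

\maketitle

\section{Introduction}

A contact structure can be lifted to any covering which branches along a contact submanifold. It is much harder to find a branched covering when the contact structures on both sides are given in advance. Tight contact structures are rigid, and the triangulations which underlie the classical constructions have no contact counterpart.

This is the main obstacle to constructing quasiregular mappings between sub-Riemannian manifolds. We show that in dimensions at least five it disappears once the degree is large. We then determine, in a range which includes all closed simply connected $5$-manifolds, which contact manifolds receive a quasiregular mapping from the Heisenberg group. We first recall the Euclidean model for this question.

\subsection{Euclidean quasiregular ellipticity}
A closed Riemannian $m$-manifold is \emph{quasiregularly elliptic} if it receives a nonconstant quasiregular mapping from $\R^m$. The first obstructions came from the fundamental group, and Gromov asked whether any simply connected manifold fails to be elliptic. After work of Bonk and Heinonen \cite{BH}, Prywes \cite{Pr} answered this by proving $b_k\le\binom mk$. Heikkil\"a and Pankka \cite{HP} then embedded the cohomology ring in $\bigwedge^*\R^m$. In the other direction, Rickman \cite{Ri} and Piergallini and Zuddas \cite{PZ} constructed branched coverings from the $4$-torus. Together these results classify the closed simply connected elliptic $4$-manifolds \cite{HP}.

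\subsection{Heisenberg quasiregular ellipticity}
A closed contact $(2n+1)$-manifold is \emph{Heisenberg quasiregularly elliptic} if it receives a nonconstant quasiregular mapping from $\Heis^n$ (see \S\ref{ss:def}). F\"assler, Lukyanenko and Tyson \cite{FLT} began the study of this notion for $n=1$. They bounded the growth of the fundamental group and settled the case of link complements. Earlier, F\"assler, Lukyanenko and Peltonen \cite[Question 2.19]{FLP} had asked which pairs of sub-Riemannian manifolds are related by a nonconstant quasiregular mapping, and whether there are cohomological obstructions. Their examples are the multi-twist maps of spheres and lens spaces.

The fundamental group gives no information about simply connected targets. For these we prove the following. All contact structures in this paper are co-oriented.

\begin{thm}\label{t:class}
Let $n\ge2$ and let $M$ be a closed connected contact $(2n+1)$-manifold with finite fundamental group. Suppose that its universal cover satisfies $b_k(\widetilde M)=0$ for $0<k<n$. Then $M$ is Heisenberg quasiregularly elliptic if and only if
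\[
b_n(\widetilde M)\le\binom{2n}{n}-\binom{2n}{n-2}.
\]
In particular, a closed contact $5$-manifold with finite fundamental group is Heisenberg quasiregularly elliptic if and only if $b_2(\widetilde M)\le5$.
\end{thm}

The contact structure plays no role. For instance, $\#_k(\Sp^2\times\Sp^3)$ is elliptic for every contact structure when $k\le5$, and for none when $k\ge6$. The mappings come from our main result, which concerns arbitrary closed contact manifolds.

\begin{thm}\label{t:main}
For every $n\ge2$ there is a number $d(n)$ with the following property. Let $N$ and $M$ be closed connected contact $(2n+1)$-manifolds, and let $f:N\to M$ be a continuous map which is surjective on fundamental groups and has degree at least $d(n)$. Then $f$ is homotopic to a contact branched covering. In particular, it is homotopic to a quasiregular mapping of bounded length distortion.
\end{thm}

Contact branched coverings are defined in \S\ref{ss:wind}. Theorem \ref{t:main} is a contact, higher-dimensional counterpart of the theorem of Edmonds \cite{Ed} that $\pi_1$-surjective maps of degree at least $3$ between $3$-manifolds are homotopic to branched coverings. Contact structures were lifted to branched coverings by Gonzalo and Geiges \cite{Ge}, and Giroux \cite{Gi} showed that every closed contact $3$-manifold covers the standard sphere in this way. By Theorem \ref{t:main}, the latter statement holds in all higher dimensions. Moreover, the standard sphere covers every contact sphere, including the overtwisted ones.

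The necessary condition in Theorem \ref{t:class} follows from part (i) of the next statement, which adapts \cite{Pr,HP}. Part (ii) shows that (i) has no general converse. We write $\A$ for the algebra of left-invariant forms on $\Heis^n$.

\begin{prop}\label{p:obs}
Let $n\ge2$.
\begin{enumerate}[(i)]
\item If a closed connected contact $(2n+1)$-manifold $M$ is Heisenberg quasiregularly elliptic, then $H^*(M;\R)$ embeds in $H^*(\A)$ as a graded algebra.
\item No contact structure on $\#_{14}(\Sp^2\times\Sp^5)$ is Heisenberg quasiregularly elliptic.
\end{enumerate}
\end{prop}

\begin{cor}\label{c:seven}
There are two closed simply connected contact $7$-manifolds with isomorphic real cohomology rings, exactly one of which is Heisenberg quasiregularly elliptic.
\end{cor}

\begin{remark}
We do not obtain a criterion for all simply connected manifolds of dimension at least $7$. We make no attempt to optimize $d(n)$.
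\end{remark}

Granting Theorem \ref{t:main} and Proposition \ref{p:obs}, we deduce the other two statements.

\begin{proof}[Proof of Theorem \ref{t:class} and Corollary \ref{c:seven}]
Since $\Heis^n$ is simply connected, $M$ is elliptic if and only if $\widetilde M$ is. The bound in Theorem \ref{t:class} equals $\dim H^n(\A)$. It is necessary by Proposition \ref{p:obs}(i) and sufficient by Example \ref{ex:high}. The manifold $\#_{14}(\Sp^2\times\Sp^5)$ carries a contact structure, since it bounds a subcritical Stein domain. Proposition \ref{p:obs}(ii) and Example \ref{ex:seven} now give the corollary.
\end{proof}

\subsection{Outline of the proof of Theorem \ref{t:main}}
The steps below correspond to the subsections of Section \ref{s:main}. Until the last step, the source may acquire extra summands $\Sp^1\times\Sp^{2n}$, which we call handles.
\begin{enumerate}
\item[\ref{ss:copies}.] A generic branched covering of large degree has many unbranched sheets over every small ball. From these we build copies of local models.
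\item[\ref{ss:lift}.] We lift a regular homotopy of a hypersurface, or of a Legendrian sphere, to an \emph{isotopy} in the source. The homotopy is cut into small lenses, and each lens is placed in a spare copy. Only boundedly many sheets are used over any point.
\item[\ref{ss:locus}.] We choose an immersed branch locus which accounts for the difference between the two contact bundles.
\item[\ref{ss:ot}.] We move the boundary of a ball until it can be filled. This gives a branched covering whose source is overtwisted, in any prescribed homotopy class of almost contact structures.
\item[\ref{ss:tight}.] The source is now $N$ with handles and one overtwisted summand. We move a Legendrian sphere in this summand until its image is a standard unknot. The surgeries which cancel the summand can then be performed on the covering.
\item[\ref{ss:handles}.] We cancel the handles by joining branch loci with tubes.
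\end{enumerate}
Legendrian surgery was used to pass from overtwisted to arbitrary contact structures by Casals, Murphy and Presas \cite{CMP}. The last step uses the classical calculus of transpositions, as in the theory of simple branched coverings. The main new ingredient is the lifting argument of \S\ref{ss:lift}.

\subsection*{Structure of the paper}
Section \ref{s:ex} derives examples of elliptic manifolds from Theorem \ref{t:main}. Section \ref{s:prelim} collects the contact topology that we need, and Section \ref{s:main} proves Theorem \ref{t:main}. Section \ref{s:obs} proves Proposition \ref{p:obs} and is independent of Sections \ref{s:prelim} and \ref{s:main}.

\section{Examples of Heisenberg quasiregularly elliptic manifolds}\label{s:ex}

\subsection{The Heisenberg group and quasiregular mappings}\label{ss:def}
Throughout, $n\ge2$, $m=2n+1$ and $Q=2n+2$. A contact form $\alpha$ orients its manifold by $\alpha\wedge(d\alpha)^n$, and contactomorphisms preserve co-orientations.

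The Heisenberg group $\Heis^n=\C^n\times\R$ has dilations $\delta_r$ and the left-invariant contact form
\[
\theta=dt+\tfrac12\sum_j(x_j\,dy_j-y_j\,dx_j),\qquad \omega:=d\theta=\sum_j dx_j\wedge dy_j .
\]
We write $X_1,\dots,X_{2n}$ for the left-invariant horizontal frame and $T=\partial_t$. We have $\A=\A_H\oplus\theta\wedge\A_H$, where $\A_H$ is generated by the $dx_j$ and $dy_j$. Multiplication by $\omega$ from $\A_H^k$ to $\A_H^{k+2}$ is injective for $k\le n-1$ and surjective for $k\ge n-1$. Hence $H^k(\A)=\A_H^k/\omega\wedge\A_H^{k-2}$ for $k\le n$.

A \emph{Heisenberg nilmanifold} is the quotient of $\Heis^n$ by a lattice. By Nomizu's theorem, the algebra $\A_\Q$ of forms with rational coefficients is a Sullivan model of the standard nilmanifold and of its finite covers.

A continuous map $f:\Heis^n\to M$ into a contact sub-Riemannian $m$-manifold is \emph{quasiregular} if it has weak horizontal derivatives in $L^Q_{loc}$, is weakly contact, and satisfies $|D_Hf|^Q\le KJ_f$ almost everywhere for some $K$. Here $J_f$ is the Jacobian of the Pansu differential. For closed $M$ this depends only on the contact structure.

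\subsection{Elliptic manifolds}

\begin{prop}\label{p:suff}
A closed connected contact $m$-manifold $M$ is Heisenberg quasiregularly elliptic under either of the following assumptions.
\begin{enumerate}[(i)]
\item There is a map of positive degree from a Heisenberg nilmanifold to $M$ which is not injective on fundamental groups.
\item $M$ is simply connected, and some morphism from its rational minimal model to $\A_\Q$ takes the orientation class to a positive multiple of $[\theta\wedge\omega^n]$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $f:N\to M$ be the map and $\Gamma=\pi_1(N)$. Replacing $M$ by a finite cover, we may assume that $f_*$ is onto. Its kernel $\Gamma_0$ is infinite and $\Gamma$ is residually finite. So some subgroup $\Gamma'$ of finite index has $[\Gamma_0:\Gamma_0\cap\Gamma']\ge d(n)$. The induced map between the covers corresponding to $\Gamma'$ and $f_*\Gamma'$ is $\pi_1$-surjective, of degree $[\Gamma_0:\Gamma_0\cap\Gamma']\deg f$. Apply Theorem \ref{t:main} and compose with the covering projections.

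(ii) The morphism is induced by a map from a nilmanifold $N$ to the rationalization $M_\Q$. The successive obstructions to lifting this map to $M$ lie in the cohomology of $N$ with constant torsion coefficients. Each comes from a finite coefficient group. It therefore vanishes on a finite cover, since finitely generated nilpotent groups are good in the sense of Serre. Thus (i) applies.
\end{proof}

\begin{example}[Highly connected manifolds]\label{ex:high}
Let $M$ be simply connected, with $b_k=0$ for $0<k<n$ and $b_n\le\dim H^n(\A)$. The space $P$ of rational forms in $\A^n_H$ annihilated by $\omega$ has dimension $\dim H^n(\A)$, and the wedge pairing on $P$ is nondegenerate. Choose subspaces $B,B'\subset P$ of dimension $b_n$ which are dual under this pairing. Then
\[
\Q\oplus B\oplus(\theta\wedge B')\oplus\Q\,\theta\wedge\omega^{n-1}\oplus\Q\,\omega^n\oplus\Q\,\theta\wedge\omega^n
\]
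is a differential subalgebra of $\A_\Q$. Its cohomology ring is isomorphic to $H^*(M;\Q)$, and we may prescribe the sign of the isomorphism in degree $m$. By Miller's theorem \cite{Mi}, an $(n-1)$-connected algebra whose cohomology satisfies Poincar\'e duality in dimension at most $4n-2$ is formal. So this subalgebra and $M$ have the same minimal model. By Proposition \ref{p:suff}(ii), every contact structure on $M$ is elliptic.
\end{example}

\begin{example}[A $7$-manifold]\label{ex:seven}
Let $n=3$. The subalgebra of $\A_\Q$ fixed by $(z,t)\mapsto(-z,t)$ has the cohomology ring of $\#_{14}(\Sp^2\times\Sp^5)$. In odd dimensions at least five, every simply connected rational Poincar\'e duality type is realized, with either orientation, by a closed simply connected stably complex manifold \cite{Su,Mv}. Such a manifold is almost contact, so it has a contact structure \cite{BEM}. The manifold obtained from our subalgebra is elliptic by Proposition \ref{p:suff}(ii).
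\end{example}

\section{Contact branched coverings: preliminaries}\label{s:prelim}

\subsection{Definition of contact branched coverings}\label{ss:wind}
For an integer $a\ge1$ put $w_a(re^{i\phi})=a^{-1/2}re^{ia\phi}$. Following \cite{FLP}, we call
\[
w(z,t)=(w_{a_1}(z_1),\dots,w_{a_n}(z_n),t)
\]
a \emph{multi-twist} of $\Heis^n$ with orders $a_j$. It is a \emph{winding} if only one order exceeds $1$. A multi-twist is Lipschitz, discrete and open. Off its branch set it preserves $\theta$, and its horizontal differential is bounded above and below.

\begin{definition}
A map $F:X\to M$ of contact $m$-manifolds is a \emph{contact branched covering} if it is locally a finite composition of windings and contactomorphisms.
\end{definition}

For compact $X$, such a map is quasiregular and has bounded length distortion. We write $i(x,F)$ for the local index and $B_F=\{i>1\}$ for the branch set. The set $F(B_F)$ lies in finitely many Lipschitz images of $(m-2)$-discs. An open subset of $X$ which is mapped contactomorphically onto $V\subset M$ is a \emph{sheet} over $V$.

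Let $(Z,\alpha)$ be a contact manifold with Hermitian line bundles $\nu_1,\dots,\nu_k$ and connection forms $\beta_i$. Near the zero section of $\bigoplus\nu_i$ we have the contact form
\begin{equation}\label{e:normal}
\alpha+\tfrac12\sum_ir_i^2\beta_i .
\end{equation}
The fibrewise maps $w_{a_i}:\nu_i\to\nu_i^{a_i}$ preserve these forms, and together they form a multi-twist in suitable Darboux charts. To see this, deform the connections locally to the trivial ones; the vector fields in Gray's theorem on the two sides correspond under the map. Every contact submanifold of codimension two has a neighborhood of the form \eqref{e:normal}, which may be chosen to extend one given near a closed subset. We use this model to define the smooth and contact structures on coverings branched along it.

\subsection{Flexibility theorems}
An \emph{almost contact structure} is a reduction of the structure group of the tangent bundle to $U(n)\times1$. We use the following results.
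\begin{enumerate}[(H1)]
\item An almost contact structure which is contact near a closed set is homotopic, relative to that set, to a contact structure. On a closed connected manifold, overtwisted contact structures which are homotopic as almost contact structures are isotopic \cite{BEM}.
\item A formal isocontact embedding of codimension two, from a closed manifold into a contact manifold of dimension at least five, is formally isotopic to an isocontact embedding \cite[Theorem 2]{CPP}.
\item The relative parametric $h$-principle holds for equidimensional immersions of open manifolds, for isocontact immersions of positive codimension, for equidimensional isocontact immersions near a polyhedron of positive codimension, for Legendrian immersions, and for subcritical isotropic embeddings \cite{Gr,EM}.
\item Let $\tau$ be the Dehn twist of $T^*\Sp^n$. The open book with page $T^*\Sp^n$ and monodromy $\tau$ is the standard sphere, and the zero section of a page is the standard Legendrian unknot. The open book with monodromy $\tau^{-1}$ is an overtwisted sphere $\Sp_\ot$. Legendrian surgery on the zero section of a page multiplies the monodromy by $\tau$ \cite{CMP,Av}.
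\end{enumerate}

\subsection{Slits and handles}\label{ss:slit}
Let $F:X\to M$ be a contact branched covering. Suppose that two disjoint open subsets of $X$ are identified by a contactomorphism commuting with $F$. A \emph{slit} is a compact co-oriented hypersurface $W$ in these sets whose boundary is a contact submanifold. Cut $X$ along both copies of $W$ and reglue the four sides crosswise. This gives a contact branched covering $F':X'\to M$. Near $\partial W$ it is the composition of $F$ with a winding of order two. The number of preimages of each point, counted with index, is unchanged.

We say that $(X',F')$ is obtained from $(X,F)$ by \emph{adding handles} if $X'$ arises from $X$ by $0$-surgeries, and $F$ and $F'$ extend to a continuous map on the trace. The handles are \emph{contact} or \emph{almost contact} according to the category of the surgeries. This terminology makes sense for continuous maps as well.

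If $W$ is a Liouville hypersurface, regluing is the Liouville connect sum of Avdek \cite{Av}. We need two cases of that construction; see \cite[\S1]{Av}.
\begin{enumerate}[(S1)]
\item Suppose that $W$ is \emph{standard}, that is, Liouville homotopic to the standard ball. Then regluing adds a contact handle.
\item Suppose that $W$ is a ribbon $D^*\Sp^n$ of a Legendrian sphere $\Lambda$, and that the second copy of $\Lambda$ is a standard unknot in a Darboux ball disjoint from the first. Then regluing performs Legendrian surgery on $\Lambda$ and a $0$-surgery.
\end{enumerate}

\begin{lemma}\label{l:slit}
Let $W$ be any smooth $2n$-disc in the two identified open sets. After an isotopy supported arbitrarily close to $\partial W$, it is a slit, and regluing along it adds an almost contact handle.
\end{lemma}

\begin{proof}
On a ball around $W$ choose a contact structure $\xi_0$, inducing the given orientation, for which $W$ is a standard slit. As the ball is contractible, $\xi_0$ is homotopic to the given structure $\xi$. This makes $(\partial W,\xi_0)$ a formal isocontact submanifold for $\xi$. Apply (H2) in a thin tubular neighborhood of $\partial W$. After the resulting isotopy, $\partial W$ is contact for $\xi$. The formal isotopy also provides a homotopy from $\xi_0$ to $\xi$ through structures for which $\partial W$ is an almost contact submanifold. Such a homotopy lifts to the double cover branched along $\partial W$. Now use (S1) for $\xi_0$.
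\end{proof}

\section{Proof of the main theorem}\label{s:main}

We fix $f:(N,\xi)\to(M,\eta)$ as in Theorem \ref{t:main}. In this section \emph{bounded} means bounded in terms of $n$ alone. The number $d(n)$ is chosen last, large compared with the finitely many such bounds that occur. Put
\[
a_*=\prod_{j=1}^{n+1}(2^j-1).
\]
All branched coverings below have index at most $2a_*^n$ at every point. We say that one has \emph{normal crossings} if near every point it is, in Darboux charts, a multi-twist with orders at most $a_*$. Sources $X$ are compact and may have boundary, near which the map is unbranched.

\subsection{General position and copies}\label{ss:copies}
For compact $E\subset X$ let
\[
\mult(F,E)=\max_{y\in M}\sum_{x\in E\cap F^{-1}(y)}i(x,F).
\]
By the continuity of the local degree, a bound for this number persists on a neighborhood of $E$, for all branched coverings uniformly close to $F$.

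\begin{lemma}\label{l:generic}
Let $E_0\supset\partial X$ and $E$ be compact, and suppose that $F(E)$ has box dimension at most $m-1$. After an arbitrarily small perturbation of $F$,
\[
\mult(F,E_0\cup E)\le\mult(F,E_0)+2ma_*^n .
\]
The perturbation is supported away from $E_0$, and is given locally by postcomposition with contactomorphisms.
\end{lemma}

\begin{proof}
Discarding from $E$ a small open neighborhood of $E_0$, we may assume that the two sets are disjoint. Choose $\delta>0$ so that, for all maps near $F$, a $\delta$-ball contains at most $2a_*^n$ points of any fiber, counted with index. It suffices to ensure that no fiber contains $m+1$ points of $E$ at mutual distances at least $\delta$.

Since $F$ is discrete, $E$ is a finite union of compact sets $E_j$, each contained in an open set $O_j\Subset X\setminus E_0$ with $\diam O_j<\delta/3$ and $F(E_j)\cap F(\partial O_j)=\emptyset$. We need
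\[
F(E_{j_0})\cap\dots\cap F(E_{j_m})=\emptyset\quad\text{whenever the $O_{j_i}$ are pairwise disjoint.}
\]
These are finitely many open conditions, so we treat them one at a time. On each $O_{j_i}$ compose $F$ with a small contactomorphism supported off $F(\partial O_{j_i})$. Take it from a finite-dimensional family whose evaluation maps are submersions on $F(E_{j_i})$. The bad parameters form a set of codimension at least $(m+1)-m=1$.
\end{proof}

Let $G:P\to M$ be another contact branched covering. A \emph{copy} of an open set $O\subset P$ is a contact embedding $e:O\to X$ with $F\circ e=G$. The next two results assume the following.
\begin{enumerate}
\item[$(*)$] Every point of $M$ has at least $d(n)$ preimages under $F$, counted with index. The set $E\supset B_F\cup\partial X$ is compact and $\mult(F,E)$ is bounded. The map $G$ is defined and has normal crossings near a compact set $A\subset P$, and $\mult(G,A)$ is bounded.
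\end{enumerate}

\begin{lemma}\label{l:copies}
Assume $(*)$, and let $q$ be bounded. After regluing along standard slits in $X\setminus E$, the set $A$ is covered by finitely many open sets, each of which has $q$ copies in the complement of $E$. All these copies are pairwise disjoint. The new branch points have index at most $a_*^n$, and no slits are needed if $G$ is unbranched.
\end{lemma}

\begin{proof}
Over every sufficiently small ball of $M$ there are at least $d(n)-\mult(F,E)$ sheets in $X\setminus E$. Cover $M$ by small convex Riemannian balls $V_\alpha$ of equal radius, each meeting boundedly many others. A sheet over $V_\alpha$ meets at most one sheet over $V_\beta$. So for any bounded $q'$ we can greedily select $q'$ sheets over each $V_\alpha$, all pairwise disjoint.

Choose compact sets $V_\alpha'\subset V_\alpha$ which still cover $M$. If the radius is small, $A\cap G^{-1}(V'_\alpha)$ splits into boundedly many compact pieces, each lying in a chart where $G$ is a multi-twist $w$. For unbranched $G$ this finishes the proof.

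In general, we claim the following for every ball $B\subset\Heis^n$ of radius $r$. There is a ball $B^*\supset w(B)$ of radius $Cr$, with $C$ bounded, such that $\prod a_j$ sheets over $B^*$ can be reglued along standard slits so as to contain a copy of $B$.

Suppose first that $w$ is a winding of order $a$. If $B$ is far from the axis compared with $r$, then $w$ is injective on $B$ and there is nothing to do. Otherwise we enlarge, translate and dilate $B$ to the unit ball about the origin. Any standard slit can be moved by a contactomorphism so that, in a large ball about the origin, its boundary is the axis with the normal form \eqref{e:normal}. Joining $a$ sheets cyclically along this slit gives the copy, and amounts to $a-1$ regluings of standard type. For a general multi-twist we use induction on the number of winding factors: copies of the outer factors serve as sheets for the innermost one. This proves the claim.

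Now cover each piece by $r$-balls centered in an $r$-separated set, with $r$ so small that all the balls $B^*$ lie in $V_\alpha$. The map $w$ has Jacobian $1$, and its degree and Lipschitz constant are bounded. By a volume count, each $B^*$ meets boundedly many others. So they fall into boundedly many disjoint families. We assign $qa_*^n$ of the selected sheets to each family of each piece, and apply the claim.
\end{proof}

\subsection{Lifting regular homotopies}\label{ss:lift}
We treat two situations together.
\begin{enumerate}[(a)]
\item $\Sigma=\Sp^{2n}$, $P=\Sigma\times\R$ and $g=1$. The map $G$ is an immersion, and $P$ carries the induced contact structure. We write $\Gamma(u)$ for the graph of a function $u$ on $\Sigma$.
\item $\Sigma=\Sp^n$, $P=J^1\Sigma$ with the contact form $dt-p\,dx$, and $g$ is a nowhere vanishing function on $\Sigma$. We write $\Gamma(u)$ for the graph of the $1$-jet of $u$.
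\end{enumerate}
In both cases let $A=\bigcup_{0\le s\le1}\Gamma(sg)$.

\begin{prop}\label{p:lift}
Assume $(*)$. Let $e$ be a copy of a neighborhood of $\Gamma(0)$ with $e(\Gamma(0))\subset E$. In case (a), $e(\Gamma(0))$ may be a boundary component, with $X$ on the side $t\ge0$.

After regluing along finitely many slits, the germ of $e$ extends to a copy of a neighborhood of $\bigcup_s\Gamma(u_s)$. Here $u_s$ is a monotone path of functions from $0$ to $g$, as $C^1$-close to the linear path as we wish. The slits avoid $e(\Gamma(0))$, and outside a small neighborhood of it they avoid $E$. They add almost contact handles in case (a) and contact handles in case (b).
\end{prop}

\begin{proof}
We may assume $g>0$, the other sign being symmetric.

\emph{Lenses.} Cover $\Sigma$ by the interiors of small closed discs $\Delta_1,\dots,\Delta_l$, each meeting boundedly many others. Let $\varphi_j$ be a subordinate partition of unity. For a large integer $I$ put $u_0=0$ and
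\[
u_k=\frac{i+\varphi_1+\dots+\varphi_j}{I}\,g,\qquad k=il+j,\quad 0\le i<I,\quad 1\le j\le l .
\]
The required path interpolates linearly between these functions. Define the \emph{lens} $L_k$ to be the part over $\Delta_j$ of the union of the sets $\Gamma(u)$, where $u$ is a convex combination of $u_{k-1}$ and $u_k$.

Two lenses can meet only if their discs meet and their indices $i$ differ by at most one. So we can color the lenses with a bounded number $q$ of colors, in such a way that lenses of the same color are disjoint. The number $q$ does not depend on the size of the discs or on $I$.

Apply Lemma \ref{l:copies} with this $q$. Then take the discs so small, and $I$ so large, that each lens lies in one of the open sets of that lemma. Place each lens in the copy which corresponds to its color. The placed lenses have pairwise disjoint neighborhoods $U_k$ in the complement of $E$. These are also disjoint from a small neighborhood $U_0$ of $e(\Gamma(0))$.

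\emph{Induction.} Put $A_k=\Gamma(0)\cup L_1\cup\dots\cup L_k$. Suppose that we have a copy $e_{k-1}$ of a neighborhood of $A_{k-1}$, and that this copy and all slits made in the induction lie in $U_0\cup\dots\cup U_{k-1}$. Change coordinates in $P$ by subtracting $u_{k-1}$, or its $1$-jet. Then $A_{k-1}\subset\{t\le0\}$ and $L_k\subset\{t\ge0\}$. Moreover $A_k\cap\{t=0\}$ is the zero section, because a function of one sign has vanishing differential at its zeros.

Choose a coordinate disc $\{|x|\le R\}$ slightly larger than $\Delta_j$. In the two cases let
\[
W=\{|x|\le R,\ t=\delta\},\qquad\text{respectively}\qquad
W=\Bigl\{\frac{|x|^2}{R^2}+\frac{|p|^2}{\rho^2}\le1,\ t=\delta+\varepsilon\,x\cdot p\Bigr\},
\]
where we choose first $\rho$, then $\delta$, then $\varepsilon$ small and positive. In case (b) the contact form restricts on $W$ to $\varepsilon x\,dp-(1-\varepsilon)p\,dx$. Its Liouville field is $\varepsilon x\partial_x+(1-\varepsilon)p\partial_p$, so $W$ is a standard slit.

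By compactness, the points of $L_k$ with $t\le2\delta$ are as close to the zero section as we wish. Hence $W$ misses $A_{k-1}$, and $\partial W$ misses $A_k$. The disc $W$ divides $A_k$ into a lower part, which lies in the domain of $e_{k-1}$, and an upper part, which lies in $L_k$. In case (a) we adjust $W$ near its boundary by Lemma \ref{l:slit}, which does not affect these properties.

A neighborhood of $W$ now has two disjoint copies, one given by $e_{k-1}$ and one in $U_k$. Reglue along them. Define $e_k$ by $e_{k-1}$ near the lower part of $A_k$, and by the copy in $U_k$ near the upper part. After the crosswise gluing these definitions agree along $W$. Thus $e_k$ is a local contactomorphism which is injective on $A_k$, and so it is a copy of a neighborhood of $A_k$.
\end{proof}

The new branch points have index at most $2a_*^n$. Lemma \ref{l:generic} restores a fixed bound for $\mult(F,B_F)$, without changing $F$ near a prescribed compact set of bounded multiplicity. We do this after every application of Proposition \ref{p:lift}. \emph{The proposition can therefore be applied any number of times with the same $d(n)$.} To \emph{reserve} a sheet means to include its closure in $E$ and $E_0$, so that it is never modified.

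\subsection{Choice of the branch locus}\label{ss:locus}

\begin{prop}\label{p:locus}
Let $J$ be an almost contact structure on $N$. There is a self-transverse immersed closed submanifold $D\subset N$ of codimension two such that the following hold after homotopies of $J$ and $f$.
\begin{enumerate}[(i)]
\item Near $D$, the structure $J$ is contact, and $f$ is a contact branched covering with normal crossings and branch set $D$.
\item The differential of $f$ near $D$ extends over $N\setminus D$ to an isomorphism $TN\to f^*TM$ of almost contact structures.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\zeta$ be the complex $n$-plane bundle of $J$.

\emph{Step 1: $K$-theory.} Let $D$ be immersed with oriented normal bundle $\nu$, regarded as a complex line bundle. Assign an order $a\ge2$ to each component. On the disc bundle of $\nu$, the $(a-1)$st power of the tautological section gives a map $\nu\to\nu^a$ which is invertible off the zero section. The direct sum of these difference classes over the sheets of the immersed disc bundle is a class $\kappa(D)\in\widetilde K(N)$. We claim that every class arises in this way, with orders $2$ and $a_*$.

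Regard $\C P^\infty$ as the Thom space of the universal line bundle, and let $\mathcal L=\mathcal O(1)$. Let $\Pi$ be the group of stable maps $N_+\to\C P^\infty$. Every $u\in\Pi$ is the Pontryagin--Thom class of an immersion $D$ as above \cite{KS}. Pullback by $u$ is the direct image under the immersion of the disc bundle, that is, the sum over the sheets. If $D$ has order $a$, we obtain
\[
\kappa(D)=u^*(\mathcal L^a-\mathcal L)=\bigl((\mu_a-1)\circ u\bigr)^*(\mathcal L-1),
\]
where $\mu_a:\C P^\infty\to\C P^\infty$ classifies $\mathcal L^a$. Segal's theorem \cite{Se} states that the homomorphism $\Pi\to\widetilde K(N)$, $u\mapsto u^*(\mathcal L-1)$, is onto. So it suffices to show that
\[
(\mu_2-1)\Pi+(\mu_{a_*}-1)\Pi=\Pi,
\]
which we check at each prime $\ell$. The stable map $\mu_a-1$ acts on $\widetilde H_{2j}$ by $a^j-1$. If $\ell$ divides $a_*$, then $\mu_{a_*}-1$ is an $\ell$-local equivalence. Otherwise the cofiber of $\mu_2-1$ is $\ell$-locally $(m+2)$-connected, and $\mu_2-1$ is onto on $\Pi_{(\ell)}$. This proves the claim.

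We fix a self-transverse $D$ with $\kappa(D)=[f^*\eta]-[\zeta]$.

\emph{Step 2: the contact structure near $D$.} Let $Z_k$, $1\le k\le n$, be the $(m-2k)$-manifold where exactly $k$ sheets meet. Identify neighborhoods of the $Z_k$, compatibly with each other, with neighborhoods of the zero sections of $\nu_1\oplus\dots\oplus\nu_k$. The summands are ordered only locally, which does not matter below. We bring $J$ into the form \eqref{e:normal} near $Z_k$ by descending induction on $k$.

Near the deeper strata, $J$ already has this form along $Z_k$. The inclusion
\[
SO(m-2k)/U(n-k)\longrightarrow SO(m)/U(n)
\]
is $(m-2k)$-connected. So after a relative homotopy, $J$ splits along $Z_k$ into $\bigoplus\nu_i$ and an almost contact structure on $Z_k$. By (H1) we may take the latter to be contact. It remains to extend the contact form and the connections over $Z_k$, and to use \eqref{e:normal}.

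\emph{Step 3: the bundle isomorphism.} Near $Z_k$ we now have the fibrewise multi-twist $w^{(k)}:\bigoplus\nu_i\to\bigoplus\nu_i^{a_i}$. Pull back the contact bundle of its target, and glue it to $\zeta|_{N\setminus D}$ by the differential of $w^{(k)}$. These gluings are compatible and define a bundle $\zeta^D$ on $N$. The differential of $w_a$ is homotopic to rotation by $(a-1)\phi$. Hence
\[
[\zeta^D]=[\zeta]+\kappa(D)=[f^*\eta].
\]
Complex $n$-plane bundles over a $2n$-complex are determined by their stable classes. So $\zeta^D$ and $f^*\eta$ are isomorphic outside a ball, and differ by an element of $\pi_{2n}(U(n))$.

This finite cyclic group is generated by the class $c$ of the contact bundle of the standard sphere, whose frame bundle is $U(n+1)\to\Sp^m$. The winding of order two from the standard sphere to itself pulls $c$ back to $2c$. Therefore adding to $D$ a small standard contact unknot $\Sp^{m-2}$ of order two changes $\zeta^D$ by $c$. After adding a suitable number of these, $\zeta^D\cong f^*\eta$.

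\emph{Step 4: the map near $D$.} We use descending induction again. The isomorphism restricts along $Z_k$ to a formal isocontact immersion $Z_k\to M$, together with an identification of its normal bundle with $\bigoplus\nu_i^{a_i}$. Near the deeper strata these data are already genuine. By (H3) and the contact neighborhood theorem, they are homotopic to a contact immersion of a neighborhood of $Z_k$ in $\bigoplus\nu_i^{a_i}$. Compose this immersion with $w^{(k)}$, and extend the homotopy of the map and of the isomorphism over $N$. At the end, (i) and (ii) hold.
\end{proof}

\subsection{A branched covering with overtwisted source}\label{ss:ot}

\begin{prop}\label{p:ot}
Let $J$ be an almost contact structure on $N$ inducing its orientation. There is a contact branched covering $F:X\to M$ with normal crossings such that $X$ is closed and overtwisted, and $(X,F)$ is obtained from $((N,J),f)$ by adding almost contact handles.
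\end{prop}

\begin{proof}
Take $D$ from Proposition \ref{p:locus}, and a closed ball $B$ in the connected set $N\setminus D$. By (H3) we may assume that $f$ is an immersion on $N\setminus(D\cup\operatorname{int}B)$, and that $J$ is the induced contact structure there. On $B$ we retain a formal immersion $\Phi_0$ inducing $J$.

Join $\Phi_0$ to a small embedding $\Phi_1:B\to M$ by formal immersions $\Phi_s$. By (H3) we may take them to be genuine near $\partial B$. By general position, each $\Phi_s|_{\partial B}$ is at most $(m+1)$-to-one. For nearby parameters, one of these spheres is a graph over the other in an immersed bicollar. Thus, up to homotopy with fixed ends, the regular homotopy of $\partial B$ is a finite sequence of moves across thin immersed collars. Each collar has multiplicity at most $m+1$, and each move is either outward or inward with respect to $N\setminus B$. Let $r$ be the number of moves.

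\emph{Temporary sheets.} Choose closed Darboux balls $V_j\subset M$, with boundaries in general position, which cover each point at least $d(n)+(m+1)r$ times. Put
\[
X=(N\setminus\operatorname{int}B)\sqcup\bigsqcup_jV_j,
\]
with the evident map $F$. Let $\widehat X$ be the closed almost contact manifold obtained by restoring $B$ and completing each $V_j$ to a standard sphere. Extend $F$ continuously to $\widehat X$, using $\Phi_0$ on $B$ and mapping the cap of $V_j$ into $V_j$. The map on each of these spheres is null-homotopic.

\emph{Filling $B$.} We perform the moves in order. For an outward move, attach the collar to $X$. For an inward move, Proposition \ref{p:lift}(a) embeds the collar in $X$ after adding handles, and we delete it from $X$. A move lowers the number of preimages of a point by at most $m+1$, so $(*)$ persists.

Apart from the handles, each move is a continuous deformation of $(X,F)$. The formal immersion of $B$ follows it by homotopy lifting, and the almost contact structure of $\widehat X$ changes only by a homotopy. At the end, the formal immersion of $B$ is homotopic relative to the boundary to $\Phi_1$. We fill in $B$ by this embedding.

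\emph{Removing the temporary sheets.} The map on $\widehat X$ still has degree $\deg f$, and each remaining cap has degree $-1$ over $V_j$. So a generic point $y$ has $\deg f+\sum_j\mathbf 1_{V_j}(y)$ preimages in $X$. Choose small disjoint Darboux balls $V'_j\subset\operatorname{int}V_j$, and reserve a sheet over a neighborhood of each. Use Proposition \ref{p:lift}(a) to embed the collars $V_j\setminus\operatorname{int}V_j'$, one after another, and transfer them from $X$ to the caps. The number of preimages never drops below $\deg f\ge d(n)$.

The $j$th boundary component of $X$ now has a collar mapped onto an inner collar of $\partial V_j'$. Remove the interior of $V'_j$ from its reserved sheet, and glue the two boundary spheres. The map is a local contactomorphism across the seam, and the effect on $\widehat X$ is to add a handle. The resulting manifold $X$ is closed. It is connected, because a component built from the spheres alone would have degree zero. Absorbing the standard spheres, we see that it is obtained from $N$ by adding handles.

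\emph{An overtwisted disc.} By (H3), a ball around the model overtwisted disc has a contact immersion into $\Heis^n$. Fix one for each $n$, and dilate it into a Darboux chart of $M$. Choose a small sphere in this ball which encloses no point of the disc and whose image has a sheet over it. Apply Proposition \ref{p:lift}(a) to the shell between that sphere and the boundary of the ball. The new source contains an overtwisted disc.

All slits in this proof lie where the map is unbranched, so $F$ has normal crossings.
\end{proof}

\subsection{Removal of the overtwisted summand}\label{ss:tight}
Let $\Lambda\subset\Sp_\ot$ be the zero section of a page. Let $B_\ot\supset\Lambda$ be the complement of a small Darboux ball.

\begin{lemma}\label{l:rot}
Inside $B_\ot$, the parametrized sphere $\Lambda$ is homotopic through Legendrian immersions to a standard unknot in any given Darboux ball.
\end{lemma}

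\begin{proof}
In each of the two open books in (H4), the contact bundle has a unique homotopy class of trivializations over the complement of a point. Restriction to the zero section gives two trivializations of $T\Sp^n\otimes\C$. By (H3) it suffices to show that their difference $\varrho\in\pi_n(U(n))$ vanishes. A reflection of $\Sp^n$ commutes with $\tau$, so it acts on both open books by contactomorphisms. It therefore preserves both classes of trivializations, whence $\varrho=-\varrho$. But $\pi_n(U(n))$ is $0$ or $\Z$.
\end{proof}

\begin{prop}\label{p:tight}
There is a contact branched covering $F:X\to M$, with $\mult(F,B_F)$ bounded, which is obtained from $((N,\xi),f)$ by adding contact handles.
\end{prop}

\begin{proof}
Apply Proposition \ref{p:ot} to the almost contact structure of $(N,\xi)\#\Sp_\ot$. By (H1), the resulting contact manifold $X$ is isotopic to $(N,\xi)\#\Sp_\ot$ with contact handles attached away from $B_\ot$. We identify the two. The branch set may pass through $B_\ot$ and may meet $\Lambda$.

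By Lemma \ref{l:generic} we may assume that $\mult(F,\Lambda\cup B_F)$ is bounded. Choose a small Darboux ball $V\Subset M\setminus F(\Lambda\cup B_F)$ which has a sheet $O\Subset B_\ot$. Reserve two further sheets $O_1,O_2$ over $V$. Lemma \ref{l:rot} gives a Legendrian regular homotopy in $B_\ot$ from $\Lambda$ to a standard unknot in $O$. Generically, each immersion in it is at most two-to-one. Extend it to a family $c_s$ of contact immersions of a neighborhood of the zero section of $J^1\Sp^n$.

By Lemma \ref{l:generic}, there is a perturbation $F_*$ of $F$, supported away from $\Lambda\cup\overline O$, which has bounded multiplicity on the trace of this homotopy. The maps $G_s=F_*\circ c_s$ have normal crossings and bounded multiplicity near the zero section. We keep them fixed while we modify $X$ and $F$.

For $s'$ close to $s$, the sphere at time $s'$ is the image under $c_s$ of $\Gamma(u)$, for a $C^1$-small function $u$. We reach $u$ from $0$ by increasing to a small constant greater than $u$, and then decreasing. Hence finitely many applications of Proposition \ref{p:lift}(b) lift the whole homotopy. They add contact handles away from $\Lambda$. They also produce a Legendrian \emph{isotopy} from $\Lambda$ to a sphere $\Lambda'$, a neighborhood of which is embedded by $F$ onto a neighborhood of a standard unknot in $V$.

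Take ribbons of two parallel copies of $\Lambda'$, and reglue them with the corresponding ribbons in $O_1$ and $O_2$. By (S2), this adds two handles and performs Legendrian surgery on two parallel copies of a sphere isotopic to $\Lambda$. By (H4), the monodromy $\tau^{-1}$ becomes $\tau$. So $B_\ot$ is replaced by a standard ball $B'$, and the new source is $(N,\xi)$ with contact handles.

It remains to identify the homotopy class of the map on $N$. The regular homotopy took place in $B_\ot$. It therefore extends to a homotopy, relative to $\partial B_\ot$, from the identity to a map $h:B_\ot\to B_\ot$ which sends a neighborhood of $\Lambda$ into $O$. Up to homotopy, lifting it replaces the original map $F|_{B_\ot}$ by $F\circ h$. The surgered neighborhood of $\Lambda$ is again mapped into $V=F(O)$. So on $B'$ the new map is homotopic to $F\circ h'$, where $h':B'\to B_\ot$ is the identity on the boundary. Any two such maps between balls are homotopic relative to the boundary. Hence the class of $f$ is unchanged. A last application of Lemma \ref{l:generic} bounds $\mult(F,B_F)$.
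\end{proof}

\subsection{Removal of the handles}\label{ss:handles}
Take $F:X\to M$ from Proposition \ref{p:tight}, and put $d=\deg f$ and $S=F(B_F)$. The sets $S$ and $F^{-1}(S)$ have topological dimension at most $m-2$, so they do not locally separate. Call $y\in S$ \emph{simple} if its fiber contains exactly one branch point, near which $F$ is a winding of order two in Darboux charts.

Fix $y_0\notin S$. Add $d-1$ further handles, by regluing along standard slits over disjoint small balls near $y_0$, so as to join the $d$ sheets in a chain. Then the following hold.
\begin{enumerate}[(P1)]
\item Every point of $M$ has a neighborhood with a sheet over it.
\item Call two points over $y_0$ \emph{adjacent} if there is a path from $y_0$ to a simple value, otherwise avoiding $S$, whose lifts from the two points have the same endpoint. The graph so defined on $F^{-1}(y_0)$ is connected.
\end{enumerate}

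\begin{lemma}\label{l:arc}
Assume (P1), (P2) and $d\ge3$. For every $g\in\ker(\pi_1(X)\to\pi_1(M))$ there is a path between two simple values, otherwise avoiding $S$, two of whose lifts form a loop freely homotopic to $g$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the fiber over $y_0$ of the universal cover of $X$. The group $\pi=\pi_1(X)$ acts freely on $\Omega$ with $d$ orbits. Define adjacency on $\Omega$ as in (P2). It is invariant under $\pi$ and under the monodromy action of $\pi_1(M\setminus S)$, and these two actions commute. Adjacent points $x,x'$ lie in different orbits. The meridian at the end of their path exchanges them and fixes all points of the other orbits. Consequently, if $x\sim x'\sim x''$ lie in three different orbits, then $x\sim x''$.

We claim that two points in different orbits and in the same component of the graph are adjacent. Let $x_0,\dots,x_k$ be a shortest path between them. By the rule just stated, it alternates between two orbits. By (P2), some point $x''$ of a third orbit is adjacent to $x_0$ or $x_1$. By the rule, $x''$ is adjacent to every $x_i$, and so $x_0\sim x_k$.

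By (P2), $\pi$ acts transitively on the components. So a monodromy transformation which fixes a point preserves every component. By (P1), this applies to loops in small balls and to their conjugates. Such loops generate the kernel of $\pi_1(M\setminus S)\to\pi_1(M)$, as one sees by finely triangulating a null-homotopy and pushing its edges off $S$.

Now let $x\sim x'$. A path from $x'$ to $gx'$ which avoids the preimage of $S$ projects to an element of this kernel. Hence $gx'$ lies in the component of $x'$, and $x\sim gx'$ by the claim. Concatenate the two paths which define $x\sim x'$ and $x\sim gx'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We cancel the handles one at a time. Let $(X,F)$ satisfy (P1) and (P2). Suppose that it is obtained by adding one contact handle to $(Y,G)$, where $G$ is continuous and $\pi_1$-surjective. We construct a contact branched covering $Y\to M$ which is homotopic to $G$ and again satisfies (P1) and (P2).

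\emph{The model.} In the standard sphere take two disjoint standard slits $W_1,W_2$. Join their boundaries by an isotropic arc $c_0$ which, in the normal form \eqref{e:normal}, leaves each of them along the radius opposite to the slit. Attach a thin Weinstein $1$-handle to $W_1\sqcup W_2$ along $c_0$. The result $W^+$ is again a standard slit.

Regluing two copies of the sphere along $W_1\sqcup W_2$ gives the standard $\Sp^1\times\Sp^{2n}$. In it, $c_0$ lifts to an isotropic circle $\gamma_0$ which generates the fundamental group. Regluing along $W^+$ gives the standard sphere. The two double covers differ only over an arbitrarily small ball $U_0$ around $c_0$, and topologically they differ by a surgery on $\gamma_0$.

\emph{Transplanting the model.} A path in $Y$ between the feet of the handle determines a decomposition $X=Y\#(\Sp^1\times\Sp^{2n})$. Since $G_*$ is onto, we can choose it so that the generator $g$ of the second summand maps trivially to $\pi_1(M)$. Deform the path of Lemma \ref{l:arc} to an embedded isotropic arc $c$ with distinct endpoints, radial near both of them. Its two lifts form an isotropic circle $\gamma\subset X$ in the class $g$.

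By the isotropic neighborhood theorem, a neighborhood $U$ of $c$ is contactomorphic to $U_0$, compatibly with the winding charts at the ends. This identifies a neighborhood of $\gamma$ with one of $\gamma_0$. Replace it by the part over $U_0$ of the second model cover. We obtain a contact branched covering $F':X'\to M$.

\emph{Identification of $X'$.} Regard $\gamma_0$ as lying in the summand $\Sp^1\times\Sp^{2n}$ of $X$. The framed isotropic circles $\gamma$ and $\gamma_0$ are homotopic, so their formal classes differ only by an element of $\pi_1(U(n))=\Z$. Now $\Sp^1\times\Sp^{2n}$ is the ideal boundary of $T^*\Sp^1\times\C^n$. Rotating one coordinate of $\C^n$ once along $\Sp^1$, with the compensating shift of the momentum, gives a contactomorphism which changes this integer by one. Applying a power of it to the model, we may assume that the difference vanishes.

Circles are subcritical, because $n\ge2$. So by (H3), a contact isotopy of $X$ matches the two embeddings on a neighborhood of the circle. If $U_0$ is small enough, we conclude that $X'\cong Y\#\Sp^m=Y$ as contact manifolds.

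Both the removed and the inserted piece are mapped into the ball $U$. Hence $F$ and $F'$ extend over the trace of the surgery on $\gamma$. Its $2$-handle cancels the original $1$-handle, so $F'$ is homotopic to $G$.

Over $U$ there are $d-2$ unbranched sheets, so (P1) persists. Property (P2) is witnessed by finitely many paths, which $c$ and $U$ may be chosen to avoid. This completes the induction.
\end{proof}

\section{Cohomological obstructions}\label{s:obs}

We now prove Proposition \ref{p:obs}. The reverse H\"older argument follows Prywes \cite{Pr}, and the mollification is in the spirit of Kleiner, M\"uller and Xie \cite{KMX}. Ergodic averages of pullbacks on nilpotent groups were used by Antonelli and Young \cite{AY}. The invariant in \S\ref{ss:massey} is a value of the Bianchi--Massey tensor of \cite{CN}.

Let $f:\Heis^n\to M$ be nonconstant and quasiregular. By \cite{KMX}, applied in Darboux charts, $f$ is Pansu differentiable almost everywhere and $|D_Hf|\in L^{q_0}_{loc}$ for some $q_0>Q$. We may assume that $M$ is not a real homology sphere. In this section, constants may depend on $M$ and $K$.

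\subsection{Mollification}
Write forms on $\Heis^n$ as $u=u'+\theta\wedge u''$, where $u'$ and $u''$ take values in $\A_H$. Fix a smooth symmetric probability density $\rho$ supported in the unit ball. Let $S_Ru$ be the $\rho$-average of the pullbacks of $u$ under the right translations $x\mapsto x\,\delta_Rh$. For closed $a$, Cartan's formula along the paths $t\mapsto\delta_th$ gives $a-S_Ra=dK_Ra$.

Denote by $\langle v\rangle_t$ any expression $\int k(h)v(x\,\delta_th)\,dh$, where $k$ is a smooth matrix kernel supported in the unit ball and independent of $t$. Right translation by $\delta_th$ adds to $\theta$ a constant horizontal form proportional to $t$. Suppose that $a$ is closed of degree at most $n$. Then the horizontal part of $da=0$ expresses $a''$ through the derivatives $X_ia'$. Integration by parts gives $t\langle a''\rangle_t=\langle a'\rangle_t$, with a kernel of integral zero. It follows that
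\begin{equation}\label{e:moll}
\begin{gathered}
(S_Ra)'=\langle a'\rangle_R,\qquad R\,(S_Ra)''=\langle a'\rangle_R,\qquad R\,X_i(S_Ra)'=\langle a'\rangle_R,\\
(K_Ra)'=\int_0^R\langle a'\rangle_t\,dt,\qquad (K_Ra)''=\int_0^R\langle a''\rangle_t\,dt .
\end{gathered}
\end{equation}
The first kernel integrates to the identity, and the next two integrate to zero.

Next we mollify $f$. Embed $M$ in a Euclidean space, with nearest point retraction $\pi$. For a small fixed $\varepsilon_0$, the function $s(x)=\sup\{r\le1:\diam f(B(x,r))\le\varepsilon_0\}$ is positive and $1$-Lipschitz. For $0<r<s(x)$ put
\[
G(x,r)=G_r(x)=\pi\Bigl(\int f(x\,\delta_rh)\rho(h)\,dh\Bigr).
\]
Fix $q\in(Q,q_0)$, and let $H(x)=1+\sup_{r\le C}\bigl(\fint_{B(x,r)}|D_Hf|^q\bigr)^{1/q}$. Then $H\in L^{q_0}_{loc}$. Morrey's inequality gives $\diam f(B(x,r))\le CrH(x)$ for $r\le1$, and so $1/s\le CH$. Call a form on $M$ \emph{vertical} if it is divisible by the contact form $\theta_M$.

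\begin{lemma}\label{l:moll}
The images $v$ of $r\partial_r$, $rX_i$ and $r^2T$ under $dG$ satisfy $|v|\le CrH$ and $|\theta_M(v)|\le C(rH)^2$. For a $k$-form $\psi$ on $M$, the following hold as $r\to0$.
\begin{enumerate}[(i)]
\item In $L^{Q/k}_{loc}$, $(G_r^*\psi)'$ has a limit bounded by $C|D_Hf|^k$, and $r(G_r^*\psi)''\to0$.
\item If $\psi$ is vertical, then in $L^{Q/(k+1)}_{loc}$, $(G_r^*\psi)''$ has a limit bounded by $C|D_Hf|^{k+1}$, and $r^{-1}(G_r^*\psi)'\to0$. In particular $G_r^*\vol_M\to J_f\,dx$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda=\diam f(B(x,r))$. By the ball-box theorem, $f(y)-f(x)$ for $y\in B(x,r)$ is a horizontal vector at $f(x)$ of length $O(\lambda)$, plus $O(\lambda^2)$. The scaled derivatives of the integral defining $G$ are averages of such differences against bounded kernels. Both $d\pi$ and $\theta_M$ vary by $O(\lambda)$. This gives the first assertion.

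Now blow up at a point of Pansu differentiability, in Darboux coordinates. Up to third order terms, $G_r$ is the coordinate average of $f$ plus a linear function of its covariance. In the limit, the horizontal covariance is constant. So the rescalings of $G_r$ converge smoothly to the Pansu differential followed by a vertical translation. This gives (i) and (ii) almost everywhere, and the first assertion gives domination by powers of $H$.
\end{proof}

\subsection{A reverse H\"older inequality}

\begin{lemma}\label{l:RH}
There is $p>Q$ such that $\bigl(\fint_B|D_Hf|^p\bigr)^{1/p}\le C\bigl(\fint_{3B}|D_Hf|^Q\bigr)^{1/Q}$ for all balls $B\subset\Heis^n$.
\end{lemma}

\begin{proof}
Every form of degree greater than $n$ becomes vertical after adding a form $d(\theta_M\wedge\gamma)$. By Poincar\'e duality we can therefore write $\vol_M=a_0\wedge b_0+d\tau$. Here $a_0$ and $b_0$ are closed, $1\le\deg a_0\le n$, and $b_0$ and $\tau$ are vertical.

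Closed vertical $2n$-forms span the vertical $2n$-covectors at each point. Indeed, in a Darboux chart the left-invariant ones have vertical primitives, which can be cut off. So $\tau=\sum h_jb_j$ with $b_j$ closed and vertical. Thus $\vol_M$ is a finite sum of products $a\wedge b$ of closed forms, with $1\le k=\deg a\le n$ and $b$ vertical.

By scaling, let $B$ be the unit ball. Let $\chi$ be a cutoff between $B$ and $2B$, and put $a_r=G_r^*a$ and $b_r=G_r^*b$. For $0<\varepsilon<1$,
\[
\int\chi\,a_r\wedge b_r=\int\chi\,S_\varepsilon a_r\wedge b_r-\int d\chi\wedge K_\varepsilon a_r\wedge b_r .
\]
By \eqref{e:moll}, with norms taken over $3B$, the right side is at most
\[
C_\varepsilon\|a_r'\|_1\|b_r\|_1+C\varepsilon\|a_r'\|_{Q/k}\|b_r\|_{Q/(Q-k)}+C\|ra_r''\|_{Q/k}\|r^{-1}b_r'\|_{Q/(Q-k)} .
\]
Let $r\to0$ and sum over the products. Lemma \ref{l:moll} and quasiregularity give
\[
\fint_B|D_Hf|^Q\le C_\varepsilon\Bigl(\fint_{3B}|D_Hf|^{Q-1}\Bigr)^{Q/(Q-1)}+C\varepsilon\fint_{3B}|D_Hf|^Q .
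\]
For small $\varepsilon$ this is the hypothesis of Gehring's lemma in the form of Giaquinta and Modica, which holds in doubling metric measure spaces \cite{ZG}.
\end{proof}

\subsection{Proof of Proposition \ref{p:obs}(i)}
Decrease $q$ so that $q<p$. The integral of $|D_Hf|^Q$ over $\Heis^n$ is infinite, since otherwise Lemma \ref{l:RH} on large balls would force $D_Hf=0$. Hence there are balls $B_j$ on which this integral tends to infinity and is comparable with the integral over $8B_j$. This is Rickman's hunting lemma: for large $R$, nearly maximize the integral among the balls $B(x,(R-d(0,x))/16)$.

After a translation and a dilation, $B_j$ becomes the ball $B(0,R_j)$, and the integral over it equals $R_j^Q$. For the rescaled map $f_j$, Lemma \ref{l:RH} and the maximal theorem give $\fint_{B(0,3R_j/2)}H^p\le C$.

Choose a smooth function $\sigma$ with $s/4\le\sigma\le s/2$ and $|X^I\sigma|\le C_Is^{1-|I|}$, and put $g_j(x)=G(x,\sigma(x))$. Then $|X^Ig_j|\le C_Is^{-|I|}$ for every nonempty word $X^I$ in the horizontal fields. Let $\chi_j$ be the dilate of a fixed cutoff, equal to $1$ on $B(0,R_j)$ and supported in $B(0,5R_j/4)$. Apply Stokes' theorem on $\{\varepsilon<r<\sigma(x)\}$ and let $\varepsilon\to0$. By Lemma \ref{l:moll},
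\[
\Bigl|\int\chi_j\,g_j^*\vol_M-\int\chi_jJ_{f_j}\Bigr|\le C\int\bigl(|\nabla_H\chi_j|+|T\chi_j|\bigr)H^Q\le CR_j^{Q-1}.
\]
So $\int\chi_j\,g_j^*\vol_M\ge cR_j^Q$ for large $j$.

Choose $x$ at random with density proportional to $\chi_j$, and consider the map $g_j(x\,\cdot)$. Since $s$ is $1$-Lipschitz, $s(y)^{Q-p}\le C\int_{B(y,1)}s^{-p}$. Hence the laws of these maps are tight in $C^\infty(\Heis^n,M)$. Any limit law is invariant under translations. We pass to a suitable ergodic component of one, using $p>Q$ for uniform integrability. This gives an ergodic random smooth map $g:\Heis^n\to M$ with
\[
\E\bigl(|X_ig|^p+|Tg|^{p/2}\bigr)<\infty,\qquad \E\,g^*\vol_M>0 .
\]

A smooth form $u$ which depends equivariantly on $g$, and is integrable, has a mean $\E u\in\A$. If $du$ is integrable too, then $\E\,du=d\,\E u$, as one sees by pairing with test forms. Call such a $k$-form \emph{admissible} if $u'\in L^{p/k}$ and $u''\in L^{p/(k+1)}$ with respect to the probability measure. Pullbacks by $g$, elements of $\A$, and their products are admissible.

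Let $a$ and $b$ be closed admissible forms of complementary degrees, with $1\le\deg a\le n$. By \eqref{e:moll} and H\"older's inequality, $K_Ra\wedge b$ is integrable. Hence $\E(a\wedge b)=\E(S_Ra\wedge b)$. By the mean ergodic theorem, $\langle v\rangle_R$ converges in norm to $(\int k)\,\E v$ as $R\to\infty$. So $S_Ra\to\E a$, and
\[
\E(a\wedge b)=\E a\wedge\E b .
\]
For closed admissible forms of arbitrary degrees, apply this identity to $a$ and $b\wedge c$, where $c\in\A$ is closed. Poincar\'e duality in $H^*(\A)$ then shows that $\E(a\wedge b)-\E a\wedge\E b$ is exact. Thus $[\psi]\mapsto[\E g^*\psi]$ is an algebra homomorphism. It is nonzero in degree $m$, and so it is injective by Poincar\'e duality on $M$. \qed

\subsection{Proof of Proposition \ref{p:obs}(ii)}\label{ss:massey}
Suppose that $n=3$ and $M=\#_{14}(\Sp^2\times\Sp^5)$. We omit wedge signs. The classes in $H^2(M)$ have representatives whose products all vanish identically, pulled back from a wedge of $2$-spheres. Since $\dim H^2(\A)=14$, the embedding above is onto in degree two. Put $\omega_j=dx_j\,dy_j$. We obtain closed admissible $2$-forms $a,c$ with $a^2=ac=0$, whose means $a_0,c_0$ equal $\omega_1,\omega_2$ modulo $\omega$.

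Put $a_R=S_Ra$, $c_R=S_Rc$, $\alpha=K_Ra$ and $\gamma=K_Rc$, and let
\[
u=-\alpha a-a_R\alpha,\qquad v=-\alpha c-a_R\gamma .
\]
Then $du=a_R^2$, $dv=a_Rc_R$ and $uc_R-va_R=d(u\gamma)$. Every product below has at most three random factors, each with the integrability of an admissible $2$-form. All of them are therefore integrable, and
\begin{equation}\label{e:massey}
\E(uc_Rc_0)=\E(va_Rc_0).
\end{equation}

Multiplication by $\omega$ is an isomorphism $\A_H^2\to\A_H^4$; we denote its inverse by $\omega^{-1}$. Let $\beta=\omega^{-1}(c_R'c_0)$. Then $c_Rc_0-d(\theta\beta)=\theta z$, where $z$ is linear in $c_R''$ and the $X_ic_R'$. By \eqref{e:moll} and the mean ergodic theorem, $\|z\|_{p/2}=o(1/R)$, while $\|u'\|_{p/4}=O(R)$. So the left side of \eqref{e:massey} equals
\[
\E(du\,\theta\beta)+o(1)=\theta\,a_0^2\,\omega^{-1}(c_0^2)+o(1).
\]
The right side is treated in the same way. Letting $R\to\infty$, we find
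\[
a_0^2\,\omega^{-1}(c_0^2)-a_0c_0\,\omega^{-1}(a_0c_0)=0 .
\]
This expression does not change when multiples of $\omega$ are added to $a_0$ or $c_0$. We may thus evaluate it at $a_0=\omega_1$ and $c_0=\omega_2$. Since $\omega^{-1}(\omega_1\omega_2)=\frac12(\omega_1+\omega_2-\omega_3)$, its value is $\frac12\omega_1\omega_2\omega_3\ne0$. This is a contradiction. \qed

\end{document}
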